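\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title[Iitaka's conjecture and abelian fourfolds]{On Iitaka's conjecture and the characterization of abelian fourfolds in positive characteristic}
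\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D06, 14E05, 14G17, 14J35.}
\keywords{abelian variety, Albanese morphism, Iitaka's conjecture, Kodaira dimension, numerical dimension, positive characteristic, Wronskian.}

\begin{abstract}
Let $(X,\Delta)$ be a sharply $F$-pure projective pair of index prime to the characteristic $p>0$, and suppose that $X$ maps onto a subvariety $Y$ of an abelian variety with finite stabilizer. We prove Iitaka's conjecture for $X\to Y$ when the numerical dimension of the generic fiber exceeds its Kodaira dimension by at most two. In particular the conjecture holds in relative dimension at most three. Nothing is assumed about $p$, separability or the singularities of the geometric fibers. It follows that a smooth projective fourfold of Kodaira dimension zero has surjective Albanese morphism, and that it is birational to an abelian variety exactly when its first Betti number is $8$. The main tool is a Wronskian inequality which turns pseudo-effective divisors into effective ones.
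\end{abstract}
\maketitle

\section{Introduction}
Kawamata \cite{Kaw81} proved that a complex projective manifold $X$ with $\kappa(X)=0$ maps onto its Albanese variety with connected fibers. Thus $b_1(X)\le 2\dim X$, with equality exactly when $X$ is birational to an abelian variety. In characteristic $p>0$, Hacon and Patakfalvi \cite{HP16} obtained surjectivity under the stronger hypothesis that the Frobenius stable Kodaira dimension $\kappa_S(X)$ is zero. Y.~Wang \cite{Wan16} extended this to pairs; see also \cite{Bau24}. This hypothesis fails when the trace of Frobenius is nilpotent, as it already is for non-ordinary abelian varieties. For the usual Kodaira dimension, Hacon, Patakfalvi and L.~Zhang \cite{HPZ19} treated the case where the Albanese morphism is generically finite, and L.~Zhang \cite{Zha17} treated threefolds with $p>5$. The parallel problem for nef anticanonical divisors, also raised in \cite{Wan16}, has been solved for strongly $F$-regular pairs \cite{EP23,FZ26}. The following remains, and it is the positive characteristic core of \cite[Question 1.1]{Wan16}.

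\begin{question}\label{q:alb}
Let $(X,\Delta)$ be a mildly singular projective pair in characteristic $p>0$ with $\kappa(K_X+\Delta)=0$. Is the Albanese morphism of $X$ surjective?
\end{question}

Behind this question lies Iitaka's conjecture. In positive characteristic it is known in various forms for fibers of dimension one \cite{CZ15}, for threefolds with $p>5$ \cite{EZ18,Zha17}, and over bases of general type when the Hasse--Witt matrix of the fiber is not nilpotent \cite{Pat18}. Numerical versions are studied in \cite{Eji22}. When it is stated with the generic fiber, it fails over some uniruled bases \cite{CEKZ21}. The authors of \cite{CEKZ21} expect it to hold over other bases, and the case needed for Question \ref{q:alb} is this one.

\begin{question}\label{q:iitaka}
Does Iitaka's conjecture hold over a subvariety of an abelian variety with finite stabilizer, for instance over a curve of genus at least $2$?
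\end{question}

We answer Question \ref{q:alb} up to dimension $4$ and Question \ref{q:iitaka} up to relative dimension $3$, for every $p$. Below, $\nu$ is the numerical dimension (Definition \ref{d:nu}).

\begin{thmx}[Theorem \ref{t:alb}]\label{A}
Let $(X,\Delta)$ be a sharply $F$-pure projective pair over an algebraically closed field of characteristic $p>0$, such that the index of $K_X+\Delta$ is prime to $p$ and $\kappa(K_X+\Delta)=0$. Assume that $\dim X\le4$ or, more generally, that $\nu(K_X+\Delta)\le3$. Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item The Albanese morphism of $X$ is surjective.
\item If $X$ is smooth and $\Delta=0$, then $b_1(X)\le2\dim X$, with equality if and only if $X$ is birational to an abelian variety.
\end{enumerate}
\end{thmx}

Theorem \ref{A} is deduced from the next result, in which $\dim X$ is arbitrary.

\begin{thmx}[Theorem \ref{t:iitaka}]\label{B}
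Let $(X,\Delta)$ be a projective pair over an algebraically closed field of characteristic $p>0$, such that the index of $K_X+\Delta$ is prime to $p$. Let $f\colon X\to Y$ be a surjective morphism onto a subvariety of an abelian variety with finite stabilizer. Assume that the generic fiber $(X_\eta,\Delta_\eta)$ is sharply $F$-pure, and that one of the following holds:
\begin{enumerate}[label={\rm(\alph*)}]
\item $\dim X_\eta\le3$.
\item $\nu(K_{X_\eta}+\Delta_\eta)\le\kappa(K_{X_\eta}+\Delta_\eta)+2$.
\end{enumerate}
Then $\kappa(K_X+\Delta)=\kappa(K_{X_\eta}+\Delta_\eta)+\dim Y$.
\end{thmx}

The condition on singularities is automatic when $X$ is smooth and $\Delta=0$, even if the geometric generic fiber is not reduced. We use neither minimal models nor abundance.

The proof has two parts. First we use the trace of Frobenius to show that a pluricanonical section on $X_\eta$ is spanned by sections which are positive in the direction of $Y$, at the cost of an arbitrarily small ample twist on $X$. The real difficulty is to remove this twist when the trace is nilpotent. In characteristic $0$ this is the problem isolated by Schnell \cite{Sch22}. We approach it through the following inequality, which concerns arbitrary divisors. Its terms are explained in Definition \ref{d:max}, and $L^h$ is the horizontal part of $L$.

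\begin{thmx}[Theorem \ref{t:ineq}]\label{C}
Let $L$ be a pseudo-effective $\Q$-divisor on a smooth projective variety $X$ over $\Fp$. Let $X\to B$ be an $L$-maximal separable fibration with $\dim B\ge1$ and $L^h\ge0$, and let $E$ be a spanning vertical divisor. Let $\gamma$ be a linear function which is positive on nonzero pseudo-effective classes, and let $\gamma_0$ be its minimum on the pseudo-effective classes that differ from $L$ by a vertical divisor. Then
\[
\gamma(L^h)-\gamma_0\le\max\{\nu(L/B)-1,0\}\cdot\big(\gamma(L-E)-\gamma_0\big).
\]
In particular, if $\nu(L/B)\le2$, then $L-E$ becomes $\Q$-effective after adding the pullback of any ample $\Q$-divisor on $B$.
\end{thmx}

The factor $\nu(L/B)-1$ is the only source of the bounds in Theorems \ref{A} and \ref{B}. We do not settle Question \ref{q:alb} in general in dimension $\ge5$, and we do not prove that the Albanese fibers are connected outside the equality case.

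Several ideas are borrowed. Wronskians are used as in the subspace theorem over function fields \cite{JW04}, and moving base loci as in \cite{EKL95}. The iteration in Section \ref{s:pairs} is modeled on \cite{Pau07,PS14}, and related arguments with the trace appear in \cite{Eji22,EP23}. The stabilization of relative traces comes from \cite{PSZ18}, and the difference map from \cite{Fal91,SZ98}.

\section{Notations and preliminaries}
The ground field $k$ is algebraically closed of characteristic $p>0$. Our conventions are as follows.
\begin{enumerate}
\item Varieties are normal and projective, except for subvarieties and parameter spaces. A \emph{cover} is a generically finite surjective morphism. A \emph{separable fibration} is a surjective morphism with geometrically integral generic fiber.
\item A divisor and its pullback are denoted by the same letter. We write $H$ and $H_B$ for ample divisors on $X$ and $B$. For a surjective morphism $\pi\colon X\to B$ we put $b=\dim B$ and $d=\dim X-b$, and we write $G=G^h+G^v$ for the horizontal and vertical parts of a divisor.
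\item Sections are rational functions: $H^0(X,G)=\{\sigma\mid\dv\sigma+G\ge0\}\cup\{0\}$. A divisor is \emph{$\Q$-effective} if it is $\Q$-linearly equivalent to an effective one.
\item For $L$ pseudo-effective, $G\preceq L$ means that $cL-G$ is pseudo-effective for some $c>0$. Every vertical divisor is $\preceq H_B$.
\end{enumerate}

\subsection{Numerical dimension}
We use the numerical dimension of \cite{BDPP13}.

\begin{definition}\label{d:nu}
Let $L$ be a pseudo-effective $\Q$-Cartier divisor on $X$. An \emph{approximating sequence} is a sequence of nef $\Q$-divisors $M_i$ on birational models $X_i\to X$ such that $L+t_iH-M_i$ is $\Q$-effective for some $t_i\to0$. For a surjective morphism $X\to B$, let $\nu(L/B)$ be the largest $j\le d$ such that
\[
M_i^j\cdot H^{d-j}\cdot H_B^b\not\to0
\]
for some approximating sequence. If $B$ is a point we write $\nu(L)$. The latter makes sense over any field.
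\end{definition}

It is equivalent to ask only that $L+t_iH-M_i$ be pseudo-effective. So $\nu(L/B)=\nu(L'/B)$ if $L\preceq L'\preceq L$. The average of two approximating sequences is another one, so mixed products with more than $\nu(L/B)$ approximating factors also tend to $0$. Restriction to the generic fiber gives $\nu(L/B)\le\nu(L|_{X_\eta})$. By continuity of the volume, $\nu(L)=\dim X$ only if $L$ is big.

\begin{lemma}\label{l:cover}
Let $X'\to X$ be a cover. For every approximating sequence $M_i'$ on $X'$ there is one $M_i$ on $X$ with $M_i-M_i'$ pseudo-effective. In particular $\nu(L/B)$ is unchanged by covers.
\end{lemma}
\begin{proof}
After adding a small ample divisor, $mM_i'$ is the free part of a linear system $V\subset H^0(X',m(L+t_iH))$ for some $m$. Let $N$ be the degree of the cover. For $\sigma$ in a basis of $V$, let $c_j(\sigma)\in H^0(X,jm(L+t_iH))$ be the coefficients of its characteristic polynomial. Every valuation $v$ satisfies $v(\sigma)\ge\min_jv(c_j(\sigma))/j$. So we can take for $N!\,mM_i$ the free part of the system spanned by the $c_j(\sigma)^{N!/j}$.
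\end{proof}

Recall Siu's criterion \cite[Theorem 2.2.15]{Laz04}: for nef $M,P$ on an $r$-dimensional variety, $M-P$ is big if $M^r>rM^{r-1}P$. Scaling $P$ and intersecting with $H^{r-1}$ gives
\begin{equation}\label{e:siu}
(M^r)(P\cdot H^{r-1})\le r\,(M^{r-1}\cdot P)(M\cdot H^{r-1}).
\end{equation}
This also holds when $H$ is only nef.

\begin{lemma}\label{l:sat}
We have $\nu(L)\le\nu(L/B)+b$, with equality if and only if $H_B\preceq L$.
\end{lemma}
\begin{proof}
Put $n=\dim X$ and $r=\nu(L/B)$. We claim that every approximating sequence satisfies
\begin{equation}\label{e:mixed}
M_i^j\cdot H_B^a\cdot H^{n-j-a}\to0\qquad\text{whenever }j+a>r+b.
\end{equation}
This is clear for $a\ge b$. To pass from $(j,a)$ to $(j+1,a-1)$ for $1\le a\le b$, apply \eqref{e:siu} with $P=H_B$ on each component $Z$ of a general complete intersection of class $H_B^{a-1}H^{n-j-a}$. Here $H_BH^jZ\ge1$, and $M_iH^jZ$ is bounded. This proves the claim, and $a=0$ gives the inequality.

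If $H_B\preceq L$, then $(M_i+\epsilon H_B)/2$ is an approximating sequence for small $\epsilon>0$, so equality holds. Conversely suppose $\nu=\nu(L)=r+b$, and choose $M_i$ with $M_i^\nu H^{n-\nu}\ge c>0$. There is a constant $C$ such that for each $0<t<1$ and $i\gg0$,
\[
(M_i+tH)^n\ge c\,t^{n-\nu},\qquad(M_i+tH)^{n-1}\cdot H_B\le C\,t^{n-\nu}.
\]
The second bound is \eqref{e:mixed} with $a=1$. Hence $M_i+tH-\epsilon H_B$ is big for $\epsilon<c/(nC)$. Let $i\to\infty$ and then $t\to0$.
\end{proof}

\subsection{Hasse derivatives and vertical divisors}
Let $K\subset k(X)$ be a subfield containing $k$, and let $u_1,\dots,u_d$ be a separating transcendence basis of $k(X)/K$. The $K$-linear Hasse derivatives $\partial^{(\alpha)}$ are the coefficients of the unique $K$-algebra homomorphism
\[
\theta\colon k(X)\to k(X)[[T_1,\dots,T_d]],\qquad\theta(\sigma)=\sum_\alpha\partial^{(\alpha)}\sigma\cdot T^\alpha,
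\]
with $\partial^{(0)}=\mathrm{id}$ and $\theta(u_i)=u_i+T_i$. They preserve the structure sheaf of a dense open set. We call the finitely many prime divisors outside this set \emph{bad}.

\begin{lemma}\label{l:hasse}
For each prime divisor $Z$ there is a constant $C$ with $\ord_Z\partial^{(\alpha)}\sigma\ge\ord_Z\sigma-C|\alpha|$ for all $\sigma$ and $\alpha$. Consequently, if $H\ge0$ contains the bad divisors, there is a constant $C$ such that
\[
\partial^{(\alpha)}H^0(X,G)\subset H^0(X,G+C|\alpha|H)\qquad\text{whenever }\Supp G\subset\Supp H.
\]
\end{lemma}
\begin{proof}
The series $\sum c_\alpha T^\alpha$ with $\ord_Zc_\alpha\ge-C|\alpha|$ form a ring, in which every series whose constant term is a unit of $\cO_{X,Z}$ is invertible. Each $\theta(\sigma)$ is a simple root of a polynomial over $k(X)[T]$. Solving for its coefficients recursively shows that their poles grow at most linearly (Eisenstein's theorem). Thus for large $C$ the ring contains $\theta(z)/z$ for a uniformizer $z$, as well as the images of the generators of an affine coordinate ring with localization $\cO_{X,Z}$. It then contains $\theta(\sigma)/\sigma$ for all $\sigma\ne0$.
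\end{proof}

The next lemma is a form of the usual negativity of degenerate divisors, cf.\ \cite[III.5]{Nak04}.

\begin{lemma}\label{l:vert}
Let $\pi\colon X\to B$ be a separable fibration and $E$ a vertical pseudo-effective $\Q$-Cartier divisor. Then $E+\epsilon H_B$ is $\Q$-effective for every rational $\epsilon>0$.
\end{lemma}
\begin{proof}
We may assume that $b,d\ge1$ and, by flattening, that $\pi$ is equidimensional. Write $E=\pi^*Q+E'$, where $E'\ge0$ omits some component over each prime divisor of $B$. For rational $t>0$ choose an effective $G_t\sim_\Q E+tH$. Write $G_t-E'=R_t-N_t$, with $R_t$ and $N_t$ effective and without common components. Then $N_t$ is supported on $E'$, and $R_t-N_t\sim_\Q\pi^*Q+tH$.

Cut by $b-1$ generic hyperplanes of $B$ and $d-1$ generic hyperplanes of $X$. This gives a normal surface over a curve, with connected fibers. On it $N_t^2\ge-tN_t\cdot H$, while the intersection form is negative definite on the components of $E'$ by Zariski's lemma. So the coefficients of $N_t$ are $O(t)$. Hence $\pi^*Q+tH'$ is $\Q$-effective for a fixed ample $H'$ and all $t$. Intersect with $d$ general hyperplanes and push forward. We find that $Q+tZ$ is $\Q$-effective for a fixed Weil $\Q$-divisor $Z$ and all $t$, which gives the assertion.
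\end{proof}

\subsection{$F$-singularities}\label{ss:F}
Let $(X,\Delta)$ be a pair, so that $\Delta\ge0$ and $\Lambda=K_X+\Delta$ is $\Q$-Cartier. Assume that the index of $\Lambda$ is prime to $p$, and take $K_X=\dv(dx_1\wedge\dots\wedge dx_n)$. For $q=p^e$, the trace of Frobenius is the map $\Tr^e\colon k(X)\to k(X)$ given by
\begin{equation}\label{e:trace}
\Tr^e(\sigma)^q=\partial^{(q-1,\dots,q-1)}\sigma,
\end{equation}
the derivative being taken with respect to the $x_i$. We only use exponents $e$ divisible by a fixed $e_0$ for which $(p^{e_0}-1)\Lambda$ is Cartier. For every Cartier divisor $G$, the trace maps $\cO_X((1-q)\Lambda+qG)$ to $\cO_X(G)$. The pair is \emph{sharply $F$-pure} where this map is surjective.

If the generic fiber $X_\eta$ of a morphism is sharply $F$-pure, then for sufficiently ample $H$ all the maps
\begin{equation}\label{e:surj}
\Tr^e\colon S_e:=H^0(X_\eta,(1-q)\Lambda+qH)\longrightarrow S_0=H^0(X_\eta,H)
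\end{equation}
are surjective. Indeed, each $S_{e+e_0}\to S_e$ is surjective by Fujita vanishing for the kernel of $\Tr^{e_0}$.

\section{Results for arbitrary divisors}
In this section $k=\Fp$.

\begin{definition}\label{d:max}
Let $L$ be a pseudo-effective $\Q$-Cartier divisor on $X$. A surjective morphism $\pi\colon X\to B$ is \emph{$L$-maximal} if $H_B\preceq L$ and there is no cover $X'\to X$ with a factorization $X'\to B'\to B$ into surjective morphisms such that $\dim B'>\dim B$ and $H_{B'}\preceq L$.

Suppose that $L^h\ge0$, so that $1$ is a section of $L$ on the generic fiber. A vertical $\Q$-divisor $E$ is \emph{spanning} if there is an effective ample $H$ such that, for every $t>0$,
\[
1\in k(B)\cdot H^0(X,m(L-E+tH))\qquad\text{for some }m>0.
\]
\end{definition}

For example, $L^v$ is spanning. The main result of this section says that in small numerical dimension no spanning divisor does better.

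\begin{theorem}\label{t:ineq}
Let $X$ be smooth, let $L$ be a pseudo-effective $\Q$-divisor, and let $\pi\colon X\to B$ be an $L$-maximal separable fibration with $b\ge1$ and $L^h\ge0$. Let $\gamma\colon N^1(X)_\R\to\R$ be linear and positive on nonzero pseudo-effective classes. Put
\[
\gamma_0=\min\{\gamma(L-E_0)\mid E_0\text{ a vertical $\R$-divisor},\ L-E_0\text{ pseudo-effective}\}.
\]
Then every spanning divisor $E$ satisfies
\begin{equation}\label{e:main}
\gamma(L^h)-\gamma_0\le\max\{\nu(L/B)-1,0\}\cdot\big(\gamma(L-E)-\gamma_0\big).
\end{equation}
Consequently:
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\nu(L/B)\le1$, then $L-\epsilon H_B$ is $\Q$-effective for some $\epsilon>0$.
\item If $\nu(L/B)\le2$ and $E$ is spanning, then $L-E+\epsilon H_B$ is $\Q$-effective for every rational $\epsilon>0$.
\end{enumerate}
\end{theorem}

We keep these hypotheses and assume $d\ge1$, since for $d=0$ both $\gamma(L^h)$ and $\gamma_0$ vanish. Fix Hasse derivatives of $k(X)$ over $k(B)$. The first lemma says that maximality forces Wronskians to have small order.

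\begin{lemma}\label{l:wronsk}
Suppose that $H\ge0$ contains $\Supp L$ and the bad divisors. For every $w>0$ there is $t>0$ with the following property. For all $m$, and all $\sigma_1,\dots,\sigma_N\in H^0(X,m(L+tH))$ linearly independent over $k(B)$, there are multi-indices with $|\alpha_i|\le wm$ and $\det(\partial^{(\alpha_i)}\sigma_j)\ne0$.
\end{lemma}
\begin{proof}
Let $\Omega$ be an algebraic closure of $k(X)$, and let $F=X\times_B\operatorname{Spec}\Omega$. The generic point of $X$ defines a point $x\in F(\Omega)$. Let $R_m(t)$ be the $\Omega$-span of $H^0(X,m(L+tH))$ in the function field of $F$. Let $U\ni x$ be the open set where the $u_i$ are \'etale coordinates, with $H$ removed.

Suppose that the lemma fails for $w$. A relation between the columns of the matrix $(\partial^{(\alpha)}\sigma_j)_{|\alpha|\le wm}$ gives a section of high order at $x$. So for every $t$ there are $m$ and $0\ne\sigma\in R_m(t)$ with $\ord_x\sigma\ge wm$. For rational $t>0$ and $0<\tau\le w$ put
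\[
\Sigma(t,\tau)=\{y\in U\mid\ord_y\sigma\ge\tau m\text{ for all $m$ and all }\sigma\in R_m(t)\text{ with }\ord_x\sigma\ge wm\}.
\]
These are proper closed subsets containing $x$, and they grow as $t$ and $\tau$ decrease. Among all their components through $x$ choose one of maximal dimension, say a component of $\Sigma(t_0,\tau_0)$. Let $W$ be its closure and $a\ge1$ its codimension in $F$.

Let $t\le t_0$ and $\tau\le\tau_0/2$. Then $W\cap U$ is also a component of $\Sigma(t,\tau)$. Finitely many $\sigma$ suffice to define this set, and after taking powers they have the same degree $m$. Their derivatives of order $<\tau m$ cut out $\Sigma(t,\tau)$ in $U$. They vanish to order at least $\tau_0m/2$ along $W$, and by Lemma \ref{l:hasse} they lie in $R_m(t+C\tau)$.

Let $M_i$ be an approximating sequence. Let $mM'$ be the free part of $|m(L+(t+C\tau)H)|$, on a birational model of $X$ dominating $X_i$. As $x$ is generic, $W$ has a strict transform $W_i$ on this model, and $W_i$ is not in the fixed part. Intersect $a$ general combinations of the derivatives, viewed as sections of $mM'$, discarding before each new cut the components which lie in their base locus. The result contains $W_i$ with multiplicity at least $(\tau_0m/2)^a$. Since $M'$, $M_i$ and $H$ are nef, we obtain
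\[
(\tau_0/2)^a\,W_i\cdot M_i^jH^{d-a-j}\le(M'^{\,a}M_i^jH^{d-a-j})_F.
\]
As $t,\tau\to0$, the divisors $M'$ form an approximating sequence. Therefore $a\le\nu(L/B)$, and
\begin{equation}\label{e:W}
W_i\cdot M_i^jH^{d-a-j}\to0\qquad\text{for }j>\nu(L/B)-a.
\end{equation}

Now $W$ is the geometric generic member of a flat family of geometrically integral subvarieties of fibers of $\pi$. The family dominates $X$ because $x\in W$. Cut its parameter space by general hyperplanes until the evaluation map is generically finite, and take projective models. This gives a cover $X'\to X$ and a factorization $X'\to B'\to B$ with $\dim B'=b+a$. The strict transform on $X_i$ of the generic member of the smaller family is a component of a specialization of that of $W$. So it also satisfies \eqref{e:W}, and Lemma \ref{l:cover} gives
\[
\nu(L/B')+\dim B'\le\nu(L/B)+b=\nu(L).
\]
By Lemma \ref{l:sat} we have $H_{B'}\preceq L$, contrary to maximality.
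\end{proof}

The second lemma is the only place where we need $k=\Fp$.

\begin{lemma}\label{l:torsion}
Suppose that $L-E_0\equiv P+N$, where $E_0$ is a vertical $\R$-divisor, $N$ is an effective $\R$-divisor and $P$ lies in the closed movable cone. If $P\cdot H^{d-1}\cdot H_B^b=0$, then $N^h=L^h$.
\end{lemma}
\begin{proof}
Choose a smooth point $o\in B(k)$ over which $\pi$ is flat with integral fiber $X_o$. Over an algebraically closed extension of $k$, let $\Gamma\subset B$ be the intersection of $b-1$ generic sufficiently ample divisors through $o$. Let $X_\Gamma$ be the main component of its preimage. It contains $X_o$ as a fiber.

Two general members of a linear system on $X$ without fixed components have no common component on $X_\Gamma$, except possibly the whole fiber $X_o$. Passing to the limit, we get $P^2H^{d-1}\ge0$ on $X_\Gamma$. There we also have $PH_BH^{d-1}=H_B^2H^{d-1}=0$. By the Hodge index theorem, $P$ is numerically proportional to $H_B$ on $X_\Gamma$. Hence $N^h-L^h$ plus a vertical divisor is numerically trivial on $X_\Gamma$. This is a rational linear condition. So $N^h-L^h$ is a real combination of divisors $G^h$, where $G$ is an integral divisor on $X$, numerically trivial on $X_\Gamma$, and $G^h$ is supported on $N+L^h$. It suffices to show that $G^h=0$ for each such $G$.

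Let $Z$ be the normalization of $X_\Gamma$. A multiple of $G|_Z$ comes from $\operatorname{Pic}^0(\Alb Z)$. The restriction $G|_{X_o}$ is numerically trivial and defined over $\Fp$, so it is torsion. Thus our line bundle is torsion on the abelian subvariety $A_o\subset\Alb Z$ generated by the differences of points in the fiber over $o$, and a multiple descends to $\Alb Z/A_o$. The map $Z\to\Alb Z/A_o$ contracts that fiber, hence all fibers by rigidity. So $G$ is torsion on the generic fiber of $Z\to\Gamma$. The generic point of $\Gamma$ maps to that of $B$, and taking norms shows that $G$ is torsion on the generic fiber of $\pi$.

We can therefore write $mG^h=(\dv g)^h$ for some $m>0$ and $g\in k(X)$. Each component of $\dv g$ is $\preceq L$, since this holds for $N$, for $L^h$ and for vertical divisors. If $g\notin k(B)$, then $(\pi,g)\colon X\dashrightarrow B\times\mathbb P^1$ is dominant and contradicts maximality. Hence $G^h=0$.
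\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ineq}]
Let $E_0$ attain the minimum $\gamma_0$. Write $L-E_0\equiv P+N$ with $P$ in the closed movable cone and $N\ge0$. This is the $\sigma$-decomposition of \cite[III.1]{Nak04}, whose construction does not depend on the characteristic. If $PH^{d-1}H_B^b=0$, then Lemma \ref{l:torsion} gives $\gamma(L^h)=\gamma(N^h)\le\gamma_0$, and \eqref{e:main} holds. So we assume $PH^{d-1}H_B^b>0$.

\medskip\noindent\emph{Step 1: two linear systems.}
Choose vertical $\Q$-divisors $E_i\to E_0$ with the same support as $E_0$. Choose an effective ample divisor $H'$ on $B$ with $H'+E\ge0$ and $H'+E_i\ge0$ for all $i$, and put $L'=L+H'$. Then $L\preceq L'\preceq L$, so $\pi$ is $L'$-maximal and $\nu(L'/B)=\nu(L/B)$. Take $H$ effective, very ample and as in the definition of a spanning divisor. Enlarge it to contain the bad divisors and the supports of $L,H',E,E_0$. Put $W=H^0(X,H)$.

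Approximate $P$ by $\Q$-divisors which have a multiple without fixed components. This gives $t_i\to0$, integers $m_i$ and subspaces
\[
U_i\subset H^0(X,m_i(L-E_i+t_iH))
\]
whose free parts $m_iP_i$, on birational models, satisfy $P_iH^{d-1}H_B^b\to PH^{d-1}H_B^b$. We take $m_i$ so divisible that
\[
V_i=U_i+H^0(X,m_i(L-E+t_iH))\quad\text{satisfies}\quad1\in k(B)\cdot V_i.
\]
Let $m_iM_i$ be the free part of $V_i$. Both $P_i$ and $M_i$ are approximating sequences for $L'$. Passing to a subsequence, we may assume that all the limits
\[
c_{jl}=\lim_iP_i^jM_i^lH^{d-j-l}H_B^b
\]
exist. Let $r$ be the largest value of $j+l$ with $c_{jl}\ne0$. Since $c_{10}>0$, we have $1\le r\le\nu(L/B)$. Put
\[
\varphi_{i,t}(y)=(P_i+yM_i+tH)^d\cdot H_B^b,\qquad\psi(y)=\sum_{l=0}^r\binom rlc_{r-l,l}\,y^l.
\]
Letting $i\to\infty$ and then $t\to0$, the polynomial $t^{r-d}\varphi_{i,t}$ tends to $\binom dr\psi$. By \eqref{e:siu} on an $r$-dimensional complete intersection in a general fiber, we have $c_{0r}c_{10}\le r\,c_{1,r-1}c_{01}$. So $\psi$ vanishes to order at most $r-1$ at $0$, and hence
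\begin{equation}\label{e:beta}
\beta(x):=\int_0^1\frac{\psi(sx)}{\psi(x)}\,ds\qquad\text{satisfies}\qquad\lim_{x\to0}\beta(x)\ge\frac1r.
\end{equation}

\medskip\noindent\emph{Step 2: two flags.}
Fix rational numbers $0<x,t<1$, an index $i$ with $t_i\le t$, and an integer $J>0$. Let $\ell$ be sufficiently divisible. For $s\in\{0,1/J,\dots,1\}$ consider the $k(B)$-subspaces of $k(X)$ spanned by products
\begin{align*}
R_s&=k(B)\cdot U_i^{(1+sx)\ell/m_i}\,V_i^{(1-s)x\ell/m_i}\,W^{t\ell},\\
R_s'&=k(B)\cdot U_i^{\ell/m_i}\,V_i^{(1-s)x\ell/m_i}\,W^{t\ell}.
\end{align*}
These are decreasing flags in $R=R_0=R_0'$, the first because $U_i\subset V_i$ and the second because $1\in k(B)\cdot V_i$. Put $\rho=\dim R$ and
\[
\beta_1=\frac1{J\rho}\sum_{s>0}\dim R_s,\qquad\beta_2=\frac1{J\rho}\sum_{s>0}\dim R_s'.
\]
These numbers are the average levels $s$ of bases adapted to the two flags. Multiplication by a power of a nonzero element of $U_i$ embeds $R_s'$ in $R_s$, so $\beta_2\le\beta_1\le1$.

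Since $W$ defines an embedding, $\dim R_s'$ is the Hilbert function of a birational image of the generic fiber. Thus $\dim R_s'/\rho\to\varphi_{i,t}((1-s)x)/\varphi_{i,t}(x)$ as $\ell\to\infty$. It follows that $\beta_2\to\beta(x)$ if we let, in this order,
\begin{equation}\label{e:limits}
\ell\to\infty,\qquad J\to\infty,\qquad i\to\infty,\qquad t\to0.
\end{equation}

\medskip\noindent\emph{Step 3: the Wronskian.}
Choose a basis $\sigma_1,\dots,\sigma_\rho$ of $R$ adapted to the first flag, consisting of products of elements of $U_i$, $H^0(X,m_i(L-E+t_iH))$ and $W$. A basis element of level $s$ is a section of
\[
\ell\big((1+s'x)(L-E_i)+(1-s')x(L-E)+3tH\big)
\]
for some $s'\in[s,1]$. Let $\beta_1'\ge\beta_1$ be the average of these $s'$. By Lemma \ref{l:wronsk} for $L'$, there is a nonzero Wronskian $\omega=\det(\partial^{(\alpha_j)}\sigma_l)$ with $|\alpha_j|\le w(t)\ell$, where $w(t)\to0$ as $t\to0$. By Lemma \ref{l:hasse},
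\[
Z:=\frac{\dv\omega}{\rho\ell}+(1+\beta_1'x)(L-E_i)+(1-\beta_1')x(L-E)+\epsilon H\ge0,\qquad\epsilon=3t+Cw(t).
\]
A change of basis multiplies $\omega$ by an element of $k(B)^*$. So we may compute $(\dv\omega)^h$ with a basis adapted to the second flag. On the generic fiber, the elements of $R_s'$ are sections of $\ell((1+x-sx)L+3tH)$. Therefore $Z\ge\beta_2xL^h$.

Take the limits \eqref{e:limits}, along subsequences if necessary. With $\beta=\beta(x)$, we find $\beta'\in[\beta,1]$ such that
\[
(1+\beta'x)(L-E_0)+(1-\beta')x(L-E)-\beta xL^h
\]
is pseudo-effective. This divisor differs from $(1+x-\beta x)L$ by a vertical divisor, so $\gamma$ is at least $(1+x-\beta x)\gamma_0$ on it. Rearranging, and using $\gamma(L-E)\ge\gamma_0$, we get
\[
\beta\,\big(\gamma(L^h)-\gamma_0\big)\le(1-\beta')\big(\gamma(L-E)-\gamma_0\big)\le(1-\beta)\big(\gamma(L-E)-\gamma_0\big).
\]
Now \eqref{e:main} follows from \eqref{e:beta} by letting $x\to0$.

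\medskip\noindent\emph{Step 4: the consequences.}
In case (a), applying \eqref{e:main} to $L^v$ gives $\gamma(L^h)\le\gamma_0$. We then put $E=2\epsilon H_B$, with $\epsilon$ so small that $L-E$ is pseudo-effective. In both cases we now have $\gamma(L^h)\le\gamma(L-E)$, that is, $\gamma(L^v-E)\ge0$. This holds for all $\gamma$ in the interior of the dual of the pseudo-effective cone, so $L^v-E$ is pseudo-effective. Apply Lemma \ref{l:vert} and add $L^h$.
\end{proof}

\section{Results for log pairs}\label{s:pairs}
The field $k$ is again an arbitrary algebraically closed field of characteristic $p>0$. We first prove a slightly more precise form of Theorem \ref{B}.

\begin{theorem}\label{t:iitaka}
Let $(X,\Delta)$ be a projective pair such that the index of $\Lambda=K_X+\Delta$ is prime to $p$. Let $f\colon X\to Y$ be a surjective morphism onto a positive-dimensional subvariety of an abelian variety $A$ with finite stabilizer, and let $\Theta$ be ample on $A$. Assume that $(X_\eta,\Delta_\eta)$ is sharply $F$-pure and that $\kappa_\eta=\kappa(\Lambda|_{X_\eta})\ge0$. Then $\Lambda$ is pseudo-effective and $\Theta\preceq\Lambda$. If moreover
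\[
\nu(\Lambda/Y)\le\kappa_\eta+2,
\]
then $\Lambda-\epsilon\Theta$ is $\Q$-effective for some $\epsilon>0$, and $\kappa(\Lambda)=\kappa_\eta+\dim Y$.
\end{theorem}

This implies Theorem \ref{B}. Indeed, the cases $\kappa_\eta=-\infty$ and $\dim Y=0$ are trivial, and if $\dim X_\eta\le3$ then $\Lambda|_{X_\eta}$ is big or has numerical dimension at most $2$.

We take $\Theta$ effective and very ample, containing neither $0$ nor $Y$. We take $H$ effective, very ample and as in \eqref{e:surj}. The next lemma constructs operators which remove a copy of $\Lambda$ from the twist and gain a fixed amount of $\Theta$.

\begin{lemma}\label{l:op}
There are $N\ge1$, a rational number $\delta>0$ and a finite set $\mathcal S\subset k(Y)^*$ with the following property. For all large $q$ and all $\rho\in\mathbb Z$, there is a family of operators
\[
\Phi(\sigma_1,\dots,\sigma_N)=\sum a_0\prod_{i=1}^N\Tr^e(a_i\sigma_i)^q,
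\]
in which each $a_i$ is a product of $O(q)$ elements of $\mathcal S$, uniformly in $\rho$, such that:
\begin{enumerate}[label={\rm(\roman*)}]
\item If $G$ is Cartier and all $\sigma_i\in H^0(X,(1-q)\Lambda+qG-\rho\Theta)$, then $\Phi(\sigma_1,\dots,\sigma_N)$ is a section of $N(qG-(\rho+2\delta q)\Theta)$.
\item If the $k(Y)$-span of a set $V\subset k(X)$ contains $S_e$, then the $k(Y)$-span of the values of these operators on $V^N$ contains $\sigma^{Nq}$ for every $\sigma\in S_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: the difference map.}
For suitable $y_0,\dots,y_N\in Y$, the intersection $\bigcap(Y-y_i)$ is the stabilizer of $Y$. So the map $Y^{N+1}\to A^N$, $(y_i)\mapsto(y_i-y_0)$, has a finite fiber and is generically finite. Let $\Theta_i$ be the pullback of $\Theta$ from the $i$-th factor, and put $\mathcal D=\sum_{i=1}^N(y_i-y_0)^*\Theta$. Then $\mathcal D$ is big and disjoint from the diagonal. Choose a nonzero section $g$ of $C\mathcal D-\Theta_0$ for some $C$.

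Let $\Omega$ be an algebraic closure of $k(Y)$, and let $y\in Y(\Omega)$ be the point given by the generic point. Let $(\cO,\mathfrak m)$ be the regular local ring of $Y_\Omega^N$ at $(y,\dots,y)$. It contains the copy of $k(Y)$ coming from each factor. Let $\mu$ be the order of the nonzero element $g(y,\cdot)\in\cO$.

\medskip\noindent\emph{Step 2: powers of $g$ preserve surjectivity.}
Let $\tr^e$ be the trace of $k(Y)$ for a separating transcendence basis. By duality there is a unique $k(Y)$-linear map $\psi_e\colon S_e\to F^{e*}S_0$ with $\Tr^e=(1\otimes\tr^e)\circ\psi_e$. Let $I_e$ be its image. For $e\ge e_1$ the trace factors through $S_{e_1}$, so $I_e\subset F^{(e-e_1)*}I_{e_1}$. Choose $e_1$ with $\dim I_{e_1}$ minimal. Then equality holds for all $e\ge e_1$.

Extend scalars to $\Omega$, take $N$-fold external tensor products and localize. We obtain $\cO$-modules $\mathbf S_e$ and $\mathbf I_e$ with the same properties. Put $q_1=(\mu+1)p^{e_1}$ and $M=\lfloor q/q_1\rfloor$. Then $g^M\notin\mathfrak m^{[p^{e-e_1}]}$, so $\tr^{e-e_1}(g^M\cO)=\cO$ because $\cO$ is regular. By \eqref{e:surj},
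\begin{equation}\label{e:gM}
\Tr^e(g^M\mathbf S_e)=(1\otimes\tr^{e_1})\big(\tr^{e-e_1}(g^M\cO)\cdot\mathbf I_{e_1}\big)=\Tr^{e_1}(\mathbf S_{e_1})=\mathbf S_0.
\end{equation}

\medskip\noindent\emph{Step 3: the operators.}
Put $l=6q_1$. For large even $C'$ the real quadratic form
\[
C'\sum(y_i-y_0)^2+l\sum(y_i^2-y_0^2)+2y_0^2
\]
is positive definite. Hence $C'\mathcal D+l\sum(\Theta_i-\Theta_0)+2\Theta_0$ is twice an ample divisor on $A^{N+1}$, and so is base point free. Let $v$ be a section which is a unit at the generic point of the diagonal of $Y^{N+1}$. Fix generators $z$ of the ideal of $0$ in $\cO_A(A\setminus\Theta)$. The functions $z(y_i-y_0)$ are regular near the diagonal and generate $\mathfrak m$.

Decrease $\rho$ by less than $l$ to a number $\rho'=q\rho_1+l\rho_2$ with $0\le l\rho_2<q$. Consider the functions
\[
\lambda=g^Mv^{\rho_2}\cdot\big(\text{a monomial in the $z(y_i-y_0)$ with exponents}<q\big).
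\]
They are regular at the generic point of the diagonal. So they have classes $\sum a_0\otimes\dots\otimes a_N$ in the $(N+1)$-fold tensor power of $k(Y)$ over $k(Y)^q$, and these classes define our operators $\Phi$. In this tensor power, the $q$-th power of a function $h$ equals the $q$-th power of its restriction $\bar h$ to the diagonal. In particular $1/h=h^{q-1}/\bar h^q$ if $\bar h\ne0$. Clearing in this way the denominators of $g$, $v$ and the $z(y_i-y_0)$, each of which occurs with exponent at most $q$, we see that the $a_i$ are products of $O(q)$ elements of a fixed finite set.

For (i), let $\vartheta$ be a local equation of $\Theta$ at a point of $Y$. Each $\sigma_i/\vartheta^{\rho'}$ is a section of $(1-q)\Lambda+qG$ over a neighborhood of this point. In the tensor power we have $\vartheta(y_i)^q=\vartheta(y_0)^q$. Therefore $\lambda\prod_{i=1}^N\vartheta(y_i)^{\rho'}$ is $\vartheta(y_0)^{N\rho'+M-2\rho_2}$ times the class of a regular function. For large $q$ this exponent is at least $N\rho+q/(2q_1)$. So (i) holds with $\delta=1/(4Nq_1)$.

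For (ii), the functions $\lambda(y,\cdot)$ span $g^M\cO$ modulo $\mathfrak m^{[q]}$ over $\Omega$. By \eqref{e:gM}, the element $\sigma^{\otimes N}$ is congruent modulo $\mathfrak m$ to an $\Omega$-linear combination of the elements
\[
\Tr^e\big(\lambda(y,\cdot)\,\sigma_1\otimes\dots\otimes\sigma_N\big)\equiv\sum a_0(y)^{1/q}\bigotimes_i\Tr^e(a_i\sigma_i),\qquad\sigma_i\in V.
\]
Multiply the $N$ factors in $k(X)\otimes_{k(Y)}\Omega$ and raise to the power $q$. This shows that $\sigma^{Nq}$ lies in the $\Omega$-span of the $\Phi(\sigma_1,\dots,\sigma_N)$, hence in their $k(Y)$-span.
\end{proof}

To apply Theorem \ref{t:ineq} we spread everything out over $\Fp$. Since $\kappa_\eta\ge0$, we can write $m_1\Lambda=D+\dv h$, where $m_1\ge2$ and $D$ is a Cartier divisor which is effective on $X_\eta$. Fix a basis of $S_0$ containing $1$. All the data, including $\mathcal S$ and the $x_i$ of \eqref{e:trace}, are defined over a subfield $k_0\subset k$ finitely generated over $\Fp$. Choose normal projective $\Fp$-varieties
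\[
\cX\longrightarrow\cY\longrightarrow T
\]
with function fields $k_0(X)$, $k_0(Y)$ and $k_0$, such that the generic fiber of $\cX\to T$ is $X_{k_0}$. After blowing up, $D$ and $H$ extend to Cartier divisors on $\cX$, and $\Theta$ to one on $\cY$, with $H$ and $\Theta$ effective. We extend $\Lambda$ by taking its closure.

Choose an effective ample divisor $H_T$ on $T$, which is zero if $T$ is a point. We require that its pullback contain every $T$-vertical prime divisor which occurs in $D$, $H$, $\Theta$, $\dv h$ or the divisor of an element of $\mathcal S$, or which is bad for the derivatives over $k_0$ with respect to the $x_i$. Note that $\Theta+H_T$ is big on $\cY$.

\begin{proposition}\label{p:span}
There are rational numbers $\delta',c>0$ and an effective ample divisor $\mathcal H$ on $\cX$ such that, for every $t>0$,
\[
1\in k_0(Y)\cdot H^0\big(\cX,m(D+cH_T-\delta'\Theta+t\mathcal H)\big)\qquad\text{for some }m>0.
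\]
\end{proposition}
\begin{proof}
For an integer $j\ge0$, call $(a,c)\in\Q^2$ \emph{$j$-admissible} if, for some $l>0$, the $k_0(Y)$-span of
\[
H^0\big(\cX,l(H+jD-a\Theta+cH_T)\big)
\]
contains $\sigma^l$ for every $\sigma$ in our basis of $S_0$. Such pairs exist for each $j$, because $\Theta+H_T$ is big on $\cY$. We claim that there is a constant $C$, independent of $j\ge1$, with the following property. If $(a,c)$ is $j$-admissible and $(a',c')$ is $(j-1)$-admissible, and if
\[
(\bar a,\bar c)=\Big(1-\frac1{m_1}\Big)(a,c)+\frac1{m_1}(a',c'),
\]
then $(\bar a+\delta,\bar c+C)$ is $j$-admissible.

Choose a common $l$ for the two pairs. Write $q-1=m_1u+r$ with $0\le r<m_1$. Then $r\Lambda$ is Cartier, and
\[
h^{-u}S_e\subset H^0(X_\eta,qH-r\Lambda).
\]
For each $r$, the module $\bigoplus_{n\ge0}H^0(X_\eta,nH-r\Lambda)$ is finite over the algebra generated by the $\sigma^l$. So $h^{-u}S_e$ lies in the span of the products of one of finitely many generators with $q/l-O(1)$ factors $\sigma^l$. Expand $\lceil u/l\rceil$ of these factors using $(a',c')$, and the others using $(a,c)$. The total multiple of $D$ which occurs is at most $qj-u$, and differs from it by a bounded amount. The vertical poles of the generators and of this bounded difference are removed by a function on $\cY$, at the cost of a bounded multiple of $\Theta+H_T$. Multiplying by $h^u$, we find that $S_e$ lies in the span of the sections on $\cX$ of
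\[
(1-q)\Lambda+q(H+jD)-(q\bar a-O(1))\Theta+(q(\bar c+C_1)+O(1))H_T.
\]
Here $C_1$ depends only on $h$, and the terms $O(1)$ are independent of $q$.

Apply the operators of Lemma \ref{l:op} to these sections. Their values lie in $k_0(X)$, and by (ii) they span all the $\sigma^{Nq}$. Part (i) bounds their poles along the prime divisors dominating $T$. Along the other prime divisors we use \eqref{e:trace}: an operator involves $O(q)$ factors from $\mathcal S$ and derivatives of order $O(q)$. By Lemma \ref{l:hasse}, it adds at most $C_2qH_T$ to the sum of the pole bounds of its arguments, with $C_2$ independent of $j$. The values are therefore sections of
\[
Nq\big(H+jD-(\bar a+2\delta-O(1/q))\Theta+(\bar c+C_3+O(1/q))H_T\big),
\]
with $C_3$ independent of $j$. Taking $q$ large proves the claim.

Iterating the claim with $(a',c')$ fixed gives $j$-admissible pairs converging to $(a'+m_1\delta,c'+m_1C)$. Since $m_1\ge2$, the pair $(a'+\delta,c'+m_1C+1)$ is $j$-admissible. By induction, there is $(a_0,c_0)$ such that $(a_0+j\delta,c_0+j(m_1C+1))$ is $j$-admissible for every $j$. Take $\sigma=1$, divide by $j$, and choose $\mathcal H\ge H+|a_0|\Theta+|c_0|H_T$.
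\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iitaka}]
Put $L=D+(c+\delta')H_T$ and $G=\Theta+H_T$. By Proposition \ref{p:span}, $L-\delta'G$ is pseudo-effective, so $H_\cY\preceq L$. Restriction to the generic fiber over $T$ gives the first assertion. It also gives $\nu(L/\cY)\le\nu(\Lambda/Y)$, which we now assume to be at most $\kappa_\eta+2$.

Let $\cX\dashrightarrow B_0\to\cY$ be the relative Iitaka map of $L$, so that $\dim B_0=\dim\cY+\kappa_\eta$. This map is defined by sections of a multiple of $L$ twisted by an ample divisor from $\cY$. Hence, on a model of $\cX$,
\begin{equation}\label{e:B0}
c_1L+c_2G-H_{B_0}\quad\text{is $\Q$-effective for some }c_1,c_2>0.
\end{equation}
In particular $H_{B_0}\preceq L$. Among the covers $X'\to\cX$ with surjective morphisms $X'\to B\to B_0$ compatible with the Iitaka map and satisfying $H_B\preceq L$, choose one with $\dim B$ maximal. Then $X'\to B$ is $L$-maximal.

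This remains true if we replace $X'$ and $B$ by covers. After a purely inseparable base change and passage to the normalized reduced main component, $X'\to B$ is separable. After a generically \'etale alteration \cite{dJ96} and Stein factorization, $X'$ is smooth and $X'\to B$ is a separable fibration. We have $L^h\ge0$, and $\delta'G$ is spanning by Proposition \ref{p:span}. Lemmas \ref{l:cover} and \ref{l:sat} give
\[
\nu(L/B)+\dim B=\nu(L)=\nu(L/\cY)+\dim\cY\le\dim B_0+2.
\]

\smallskip\noindent\emph{Case 1.} If $\dim B>\dim B_0$, then $\nu(L/B)\le1$. By Theorem \ref{t:ineq}(a), $L-\epsilon G$ is $\Q$-effective on $X'$ for some $\epsilon>0$.

\smallskip\noindent\emph{Case 2.} If $\dim B=\dim B_0$, then $\nu(L/B)\le2$ and $H_{B_0}$ is big on $B$. By Theorem \ref{t:ineq}(b), $L-\delta'G+tH_{B_0}$ is $\Q$-effective for all rational $t>0$. By \eqref{e:B0}, so is $(1+tc_1)L-(\delta'-tc_2)G$. For small $t$ this gives the same conclusion as in Case 1.

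\smallskip
Push forward to $\cX$ and restrict to the generic fiber over $T$. We find that $\Lambda-\epsilon\Theta$ is $\Q$-effective on $X$ for some $\epsilon>0$. Hence $\kappa(\Lambda)=\kappa(\Lambda+n\Theta)$ for all $n\ge0$, and the latter equals $\kappa_\eta+\dim Y$ for large $n$.
\end{proof}

Theorem \ref{t:iitaka} now gives the results on the Albanese morphism.

\begin{theorem}\label{t:alb}
Let $(X,\Delta)$ be a sharply $F$-pure projective pair such that the index of $K_X+\Delta$ is prime to $p$, $\kappa(K_X+\Delta)=0$ and $\nu(K_X+\Delta)\le3$. The last condition is automatic if $\dim X\le4$. Then the Albanese morphism $a_X$ is surjective. If $X$ is smooth and $\Delta=0$, then $b_1(X)\le2\dim X$, with equality if and only if $X$ is birational to an abelian variety.
\end{theorem}
\begin{proof}
Put $\Lambda=K_X+\Delta$. On a fourfold $\Lambda$ is not big, so $\nu(\Lambda)\le3$ whenever $\dim X\le4$.

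Suppose that $a_X$ is not surjective. Let $A_0$ be the largest abelian subvariety of $\Alb X$ stabilizing $a_X(X)$, and let $Y$ be the image of $X$ in $\Alb X/A_0$. Then $Y$ has finite stabilizer. It has positive dimension, because $a_X(X)$ generates $\Alb X$. The generic fiber of $X\to Y$ is sharply $F$-pure and has $\kappa_\eta\ge0$. By the first assertion of Theorem \ref{t:iitaka} and Lemma \ref{l:sat},
\[
\nu(\Lambda/Y)=\nu(\Lambda)-\dim Y\le2.
\]
The second assertion then gives $\kappa(\Lambda)\ge\dim Y>0$, a contradiction.

For smooth $X$ we have $b_1(X)=2\dim\Alb X\le2\dim X$. If equality holds, then $a_X$ is generically finite. A generically finite Albanese morphism of a smooth projective variety of Kodaira dimension zero is birational by \cite[Theorem 0.3]{HPZ19}. The converse holds because $b_1$ is a birational invariant of smooth projective varieties.
\end{proof}

\end{document}
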